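# The exact strength of bar recursion at every type level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the strength of Spector's bar recursion at each type level. Bar recursion with branching of level $n\ge1$ and values of level $m>n$ corresponds exactly to $\beta_{n-1}$-model reflection for $\Pi^1_m$ formulas. In particular, bar recursion of level 2 has the strength of Kripke–Platek set theory with full first-order reflection. The *rule* of bar recursion of level $n+1$ defines exactly the provably recursive functions of $\Pi^1_n\text{-}\mathsf{CA}_0$, which extends Schwichtenberg's closure theorem to all levels. The resulting hierarchy is strict. We also show that the two canonical type structures of Ferreira and Oliva are models of bar recursion, answering a question of theirs.

## 1. Introduction

Spector [Sp] extended Gödel's functional interpretation from arithmetic to analysis by adding *bar recursors* $\mathrm{BR}_{\sigma,\tau}$ to Gödel's $\mathsf T$. The functional $B=\mathrm{BR}_{\sigma,\tau}YGH$ maps finite sequences $s$ of objects of type $\sigma$ to objects of type $\tau$, and satisfies

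$$
Bs=\begin{cases}Gs&\text{if }Y\hat s<|s|,\\ Hs(\lambda x.\,B(s*x))&\text{otherwise.}\end{cases}\tag{BR}
$$

We call $\sigma$ the *branching type* and $\tau$ the *value type*.

Bar recursion is still the standard way to carry a functional interpretation beyond arithmetic. Ferreira and Oliva [FO, §10] end their study of uniform interpretations by asking which choice principles these realize, and whether their new type structures support bar recursion. We answer the second question. Our main subject is the older problem behind such questions: exactly how much analysis does bar recursion of a given type provide?

We consider the following calculi.

- $\mathsf B_{n,m}$ is $\mathsf T$ with all $\mathrm{BR}_{\sigma,\tau}$ such that $\sigma$ has level $\le n$ and $\tau$ has level $\le m$. We put $\mathsf B_n=\mathsf B_{n,\infty}$.
- $\mathsf B^{\rm rule}_n$ is the closure of $\mathsf T$ under the rule of bar recursion. Given previously formed *closed* terms $Y,G,H$ with branching level $\le n$, one may introduce a constant $B$ satisfying (BR).

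We write $\mathrm{Fun}(\mathsf C)$ for the class of functions $\mathbb N\to\mathbb N$ defined by closed terms of a calculus $\mathsf C$.

### Previous results

The full calculus has the strength of second-order arithmetic (see [Sp, Tr, AF]). Howard [H1] interpreted bar induction by bar recursion, and lower bounds for fragments can be read off from his and Spector's proofs.

Exact results were available at the bottom of the hierarchy. Bar recursion of level 0 has the Bachmann–Howard ordinal [H2], and level 1 is known to be no stronger. Schwichtenberg [Sch] proved that $\mathsf T$ is closed under the rule at levels 0 and 1. Oliva and Steila [OS] strengthened this by requiring only $Y$ to be closed.

By work of Kreisel and Howard, closure fails at level 2 (see [OS, §1]). Already in 1963, bar recursion of type 2 was found to exceed the inductive definitions then accepted as constructive (see the preface of [BFPS]). I know of no earlier exact determination of the strength of $\mathsf B_n$ or $\mathsf B_n^{\rm rule}$ for any $n\ge2$.

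### New results

Let $\mathsf P[\mathsf C]$ be classical extensional arithmetic in all finite types, with quantifier-free choice and the constants and equations of $\mathsf C$. Let $\mathsf{ACA}$ be $\mathsf{ACA}_0$ with full induction. Let $\mathsf{RFN}(r,m)$ be $\mathsf{ACA}$ with the scheme

$$\varphi(a)\to\text{some countable coded $\beta_r$-model containing $a$ satisfies }\varphi(a)\qquad(\varphi\in\Pi^1_m).$$

Here a $\beta_0$-model is an $\omega$-model of $\mathsf{ACA}_0$.

**Theorem 1.** Let $n\ge1$, $0\le m\le\infty$ and $m'=\max(m,n+1)$.

(a) The second-order sentences provable in $\mathsf P[\mathsf B_{n,m}]$ are exactly the theorems of $\mathsf{RFN}(n-1,m')$.

(b) $\mathrm{Fun}(\mathsf B_{n,m})$ is the class of provably recursive functions of $\mathsf{RFN}(n-1,m')$.

The same holds for any union of these calculi and the union of the corresponding theories.

**Theorem 2.** For $r\ge1$, $\mathrm{Fun}(\mathsf B^{\rm rule}_{r+1})$ is the class of provably recursive functions of $\Pi^1_r\text{-}\mathsf{CA}_0$. Moreover, $\mathsf P[\mathsf B^{\rm rule}_{r+1}]$ has the same $\Pi^1_{r+1}$ theorems as strong $\Sigma^1_r\text{-}\mathsf{DC}_0$. Both statements remain true if the rule requires only $Y$ to be closed.

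For $r=0$, reading $\Pi^1_0\text{-}\mathsf{CA}_0$ as $\mathsf{ACA}_0$, the first statement is Schwichtenberg's theorem for number-theoretic functions.

**Theorem 3.** In each row below, $\mathsf P[\mathsf C]$ and $U$ have the same $\Pi^1_1$ theorems, and $\mathrm{Fun}(\mathsf C)$ is the class of provably recursive functions of $U$.

| Calculus $\mathsf C$ | Theory $U$ |
|---|---|
| $\mathsf B^{\rm rule}_2$ | $\Pi^1_1\text{-}\mathsf{CA}_0$ |
| $\mathsf B_{2,0}$ | $\Delta^1_2\text{-}\mathsf{CA}$ |
| $\mathsf B_1+\mathsf B_{2,0}$ | $\Delta^1_2\text{-}\mathsf{CA}+\mathsf{BI}$ |
| $\mathsf B_1+\mathsf B_{2,N+1}$, for $N\ge3$ | $\mathsf{KP}+\Pi_N$-reflection |
| $\mathsf B_2$ | $\mathsf{KP}+\Pi_N$-reflection for all $N$ |

The reflection theories have ordinal analyses by Rathjen [Ra], Pohlers and Stegert [PS], and Arai [Ar]. Theorem 3 therefore identifies the proof-theoretic ordinal of bar recursion of type 2 as the ordinal of first-order reflection.

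**Corollary 4.** For every $n\ge1$,

$$
\mathrm{Fun}(\mathsf B^{\rm rule}_n)\subsetneq \mathrm{Fun}(\mathsf B_{n,0})=\mathrm{Fun}(\mathsf B_{n,n+1})\subsetneq \mathrm{Fun}(\mathsf B_{n,n+2})\subsetneq\cdots\subsetneq\mathrm{Fun}(\mathsf B_n)\subsetneq \mathrm{Fun}(\mathsf B^{\rm rule}_{n+1}).
$$

At each strict inclusion, some function of the larger class eventually dominates every function of the smaller class.

In particular, no interpretation, whatever its clauses, can extract bounds in $\mathsf B_n$ for all $\Pi^0_2$ theorems of $\Pi^1_n\text{-}\mathsf{CA}_0$. Branching level $n+1$ is necessary and sufficient.

**Theorem 5.** The type structures $\mathcal C^=$ and $\mathcal C^\le$ of [FO] are models of bar recursion at all types.

### Method and credit

The link between the calculi and the theories is induction along well-founded $\Sigma^1_n$ relations on Baire space. The branching level matches the complexity of the relation. The value level matches the complexity of the induction formula. The rule matches induction along *provably* well-founded relations.

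Several ingredients adapt known ideas.

- Proposition 3.2 extends the equivalence of bar induction with $\omega$-model reflection, due to Friedman and refined by Jäger and Strahm [JS]. Freund [Fr] proved a set-theoretic analogue.
- The compactness argument with chains of models in Proposition 3.3 follows Pacheco and Yokoyama [PY]. See [Su] for related conservation results about reflection rules.
- Lemma 4.1 is a form of Howard's argument [H1], arranged to keep the value type low and to work for the rule.
- Section 5 refines the classical justification of bar recursion by continuity [Sca, Tr].

## 2. Conventions

**Finite types.** Types are built from $0$ by $\times$ and $\to$, and $1$ is $0\to0$. Levels are given by

$$\mathrm{lev}(0)=0,\qquad \mathrm{lev}(\sigma\times\tau)=\max(\mathrm{lev}\,\sigma,\mathrm{lev}\,\tau),\qquad \mathrm{lev}(\sigma\to\tau)=\max(\mathrm{lev}\,\sigma+1,\mathrm{lev}\,\tau).$$

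As in Spector's formulation, a finite sequence is a pair $s=(l,\alpha)$ of type $\sigma^*=0\times(0\to\sigma)$, with length $|s|=l$. The function $\hat s$ agrees with $\alpha$ below $l$ and is zero from $l$ on. We put $s*x=(l+1,\alpha')$, where $\alpha'$ is $\hat s$ with its value at $l$ changed to $x$. Concatenation with a finite or infinite sequence is written $s^\frown\gamma$.

Equality is primitive only at type 0. The theory $\mathsf P[\mathsf C]$ has induction for all formulas, extensionality, and the scheme

$$\text{QF-AC}:\qquad\forall x\exists y\,A(x,y)\to\exists F\,\forall x\,A(x,Fx)$$

for quantifier-free $A$ and all types.

The subtheory $\mathsf W[\mathsf C]$ replaces extensionality by Spector's rule: from a theorem $A\to t=t'$ with $A$ quantifier-free, infer $A\to q[t]=q[t']$. The equations of $\mathsf C$ are universal, so negative translation and Gödel's interpretation give the following (see [Ko, Ch. 10]).

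**Fact A.** Suppose $\mathsf W[\mathsf C]$ proves a sentence $\forall x\exists y\,A(x,y)$ with $A$ quantifier-free. Then it proves $\forall x\,A(x,tx)$ for some closed term $t$ of $\mathsf C$.

Closed terms of type 0 reduce to numerals [Ta], so $\mathrm{Fun}(\mathsf C)$ does not depend on a choice of model.

**Second-order arithmetic.** We follow [Si], but use function variables. The language $L_2$ is then part of the finite-type language. Tuples and countable sequences of functions are coded by single functions, and $\Pi^1_0$ means arithmetical.

A *strict* $\Sigma^1_1$ formula has the form $\exists f\forall i\,\theta$ with $\theta$ bounded. A strict $\Sigma^1_{k+1}$ formula has the form $\exists f\,\neg\varphi$ with $\varphi$ strict $\Sigma^1_k$. Over $\mathsf{ACA}_0$ every $\Sigma^1_k$ formula is equivalent to a strict one, so we ignore the distinction once $\mathsf{ACA}_0$ is available.

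A *coded model* is a sequence $M=(M_i)_i$ of functions. Each relativization $\varphi^M$ is arithmetical in $M$. Hence $\mathsf{ACA}_0$ proves that coded models satisfy each instance of full induction.

Fix a $\Pi^1_2$ sentence $\mathrm{Ax}$ axiomatizing $\mathsf{ACA}_0$, and universal $\Pi^1_j$ formulas $\pi_j(x)$. Put

$$\beta_r(M):\equiv \mathrm{Ax}^M\wedge\bigwedge_{1\le j\le r}\forall i\,\big(\pi_j^M(M_i)\to\pi_j(M_i)\big).$$

This is a $\Pi^1_r$ condition. By induction on $j\le r$, it implies that $\Pi^1_j$ formulas are absolute for $M$. So it defines the usual notion of $\beta_r$-model, and $\Sigma^1_{r+1}$ formulas true in such a model are true.

For $r\ge1$, let $\mathsf{SDC}_r$ be $\mathsf{ACA}_0+\forall a\exists M\,(a\in M\wedge\beta_r(M))$.

**Fact B** ([Si, §§VII.6, VII.7, VIII.5]).

1. $\mathsf{SDC}_r$ is equivalent to strong $\Sigma^1_r\text{-}\mathsf{DC}_0$. It extends $\Pi^1_r\text{-}\mathsf{CA}_0$ and is $\Pi^1_4$-conservative over it.
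2. $\mathsf{RFN}(n-1,n+1)$ is equivalent to $\Sigma^1_n\text{-}\mathsf{DC}$ with full induction. For $n=2$ this is $\Delta^1_2\text{-}\mathsf{CA}$.
3. (Friedman) $\mathsf{RFN}(0,\infty)$ is equivalent to $\mathsf{ACA}+\mathsf{BI}$. Here $\mathsf{BI}$ is induction for all formulas along well-founded set relations on $\mathbb N$.

## 3. Induction along projective relations

For formulas $R(x,y)$ and $S(x)$ in function variables, put

$$
\begin{aligned}
\mathrm{WF}(R)&:\equiv\neg\exists (x_i)_i\ \forall i\,R(x_i,x_{i+1}),\\
\mathrm{Ser}(R,S)&:\equiv\forall x\,\big(S(x)\to\exists y\,(R(x,y)\wedge S(y))\big).
\end{aligned}
$$

The scheme $\mathrm{TI}(n,k)$ is

$$\mathrm{WF}(R)\wedge\mathrm{Ser}(R,S)\to\forall x\,\neg S(x),$$

where $R$ is strict $\Sigma^1_n$, $S$ is strict $\Sigma^1_k$, and parameters are allowed.

The rule $\mathrm{TR}(n)$ infers $\forall x\,\neg S(x)$ from the theorems $\mathrm{WF}(R)$ and $\mathrm{Ser}(R,S)$. Here $R$ and $S$ are strict $\Sigma^1_n$ and have no parameters.

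**Lemma 3.1.** Let $0\le r<k$, and let $\varphi(a)$ be $\Pi^1_{k+1}$ with only $a$ free. There are parameter-free formulas $R_\varphi\in\Pi^1_r$ and $S_\varphi\in\Sigma^1_k$, and an arithmetical map $p\mapsto\mathrm{root}(p)$, for which $\mathsf{ACA}$ proves:

1. Every $a$ is the root of some $p$ with $S_\varphi(p)$, and $R_\varphi(p,q)$ implies $\mathrm{root}(p)=\mathrm{root}(q)$.
2. If $S_\varphi(p)$ and $\varphi(\mathrm{root}(p))$, then some $q$ satisfies $R_\varphi(p,q)\wedge S_\varphi(q)$.
3. If there is an infinite $R_\varphi$-path with root $a$, then some $\beta_r$-model containing $a$ satisfies $\varphi(a)$.

*Proof.* Write $\varphi(a)=\forall x\,\psi_0(a,x)$ and $\mathrm{Ax}=\forall x\,\psi_1(x)$. Let $\Gamma$ consist of the prenex formulas $\psi_0,\psi_1,\pi_j,\neg\pi_j$ for $1\le j\le r$, together with all formulas obtained from these by deleting initial function quantifiers. This is a finite set of formulas, each of complexity at most $\Sigma^1_k$.

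A *node* is a tuple $p=(x_0,\dots,x_l;\Delta)$. The $x_i$ are functions, and $\Delta$ is a finite set of *statements*. A statement is a formula of $\Gamma$ whose free variables have been replaced by names among $c_0,\dots,c_l$, where $c_i$ names $x_i$. The root of $p$ is $x_0$.

Let $S_\varphi(p)$ say that $p$ is a node all of whose statements are true. Truth is defined by cases over $\Gamma$. Full induction gives finite choice, so $S_\varphi$ is equivalent to a $\Sigma^1_k$ formula.

Let $R_\varphi(p,q)$ say that $p=(x_0,\dots,x_l;\Delta)$ and $q=(x_0,\dots,x_{l'};\Delta')$ are nodes with $l'>l$ and $\Delta'\supseteq\Delta$, and that the following hold.

- (a) For $i\le l$, both $\psi_0(c_0,c_i)$ and $\psi_1(c_i)$ are in $\Delta'$.
- (b) For $i\le l$ and $1\le j\le r$, either $\pi_j(c_i)$ or $\neg\pi_j(c_i)$ is in $\Delta'$.
- (c) If $\exists y\,\chi(y)\in\Delta$, with $y$ a function variable, then some $\chi(c_i)$ is in $\Delta'$.
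- (d) If $\forall y\,\chi(y)\in\Delta$, with $y$ a function variable, then $\chi(c_i)\in\Delta'$ for all $i\le l$.
- (e) Every statement of $\Delta'$ that is arithmetical or has the form $\pi_j(c_i)$ is true.

This is a $\Pi^1_r$ condition.

For (1), take $p=(a;\emptyset)$. For (2), append witnesses for the finitely many existential statements of $\Delta$, appending at least one function. Then add true statements as required by (a)–(d).

For (3), let $M=(x_i)_i$ and $\Delta_\infty$ be the unions along the path. Every statement of $\Delta_\infty$ holds in $M$. This follows from (e), (c) and (d), by external induction on the number of function quantifiers. By (a), $M$ satisfies $\varphi(a)$ and $\mathrm{Ax}$.

If $\pi_j^M(x_i)$ holds, then $\neg\pi_j(c_i)\notin\Delta_\infty$. So $\pi_j(c_i)\in\Delta_\infty$ by (b), and $\pi_j(x_i)$ is true by (e). Thus $\beta_r(M)$. ∎

**Proposition 3.2.** For $1\le n\le k$, the theories $\mathsf{ACA}+\mathrm{TI}(n,k)$ and $\mathsf{RFN}(n-1,k+1)$ are equivalent.

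*Proof.* Assume $\mathrm{TI}(n,k)$, and let $\varphi(a)$ be a true $\Pi^1_{k+1}$ formula. Use Lemma 3.1 with $r=n-1$, adding the conjunct $\mathrm{root}(p)=a$ to both $R_\varphi$ and $S_\varphi$. By (1) and (2), the resulting $S$ is nonempty and satisfies $\mathrm{Ser}(R,S)$. So $R$ has an infinite path, and (3) gives the required model.

Conversely, assume reflection, and suppose $S(a)\wedge\mathrm{Ser}(R,S)$. This statement is $\Pi^1_{k+1}$, so it holds in a $\beta_{n-1}$-model $M$ containing $a$ and the parameters. Start at $a$ and repeatedly choose the $R^M$-successor in $S^M$ of least index. This arithmetical recursion gives an infinite $R^M$-path. Since $R$ is $\Sigma^1_n$, it is an $R$-path. ∎

**Proposition 3.3.** Let $r\ge1$. If a theory $U\supseteq\mathsf{ACA}$ is closed under $\mathrm{TR}(r+1)$, then it proves every $\Pi^1_{r+1}$ theorem of $\mathsf{SDC}_r$.

*Proof.* We first show that, for $\eta(a)\in\Pi^1_{r+1}$ with only $a$ free,

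$$\text{if }\ U\vdash\forall a,M\,\big(\beta_r(M)\wedge a\in M\to\eta(a)\big),\ \text{ then }\ U\vdash\forall a\,\eta(a).\tag{$*$}$$

Apply Lemma 3.1 with $k=r+1$ and a trivially true $\varphi$. Add the conjunct $\neg\eta(\mathrm{root}(p))$ to both $R_\varphi$ and $S_\varphi$. This gives parameter-free $\Sigma^1_{r+1}$ formulas $R$ and $S$.

By (2), $U\vdash\mathrm{Ser}(R,S)$. By (3) and the premise of $(*)$, $U\vdash\mathrm{WF}(R)$. The rule gives $U\vdash\forall p\,\neg S(p)$, and (1) then gives $\forall a\,\eta(a)$.

Now suppose $\mathsf{SDC}_r\vdash\forall a\,\theta(a)$, with $\theta\in\Sigma^1_r$. Let $C_l$ be the $\Pi^1_r$ formula saying that $a\in M^1\in\dots\in M^l$ and that each $M^i$ is a $\beta_r$-model. Let $C_0$ be true. We claim that $\mathsf{ACA}_0\vdash C_l\to\theta(a)$ for some $l$.

Otherwise, compactness gives a model $\mathcal N$ of $\mathsf{ACA}_0+\neg\theta(a)$ with an infinite chain $a\in M^1\in M^2\in\cdots$ of $\beta_r$-models. Let $\mathcal N'$ have the same numbers as $\mathcal N$, and the functions that belong to some $M^i$. As the union of a chain of models of $\mathrm{Ax}$, it satisfies $\mathsf{ACA}_0$.

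For $1\le j\le r$, a $\Sigma^1_j$ formula with parameters in $\mathcal N'$ that holds in $\mathcal N$ has a witness in some $M^i$. By the Tarski–Vaught argument, $\Pi^1_r$ formulas are absolute between $\mathcal N'$ and $\mathcal N$. Hence $\mathcal N'$ satisfies $\neg\theta(a)$ and each $\beta_r(M^i)$. So it is a model of $\mathsf{SDC}_r+\neg\theta(a)$, a contradiction.

Finally, if $U\vdash C_{i+1}\to\theta(a)$, then $U\vdash C_i\to\theta(a)$. This is $(*)$ for the $\Sigma^1_r$ formula $C_i\to\theta(a)$, with the tuple $(a,M^1,\dots,M^i)$ as its argument. After $l$ applications we obtain $U\vdash\forall a\,\theta(a)$. ∎

## 4. Lower bounds

In $\mathsf W[\mathsf C]$ we apply the extensionality rule only to defining equations and to elementary identities about finite sequences. These are theorems with quantifier-free premises, so the applications are legitimate.

**Lemma 4.1.** Let $Q(s)$ be $\exists u^\rho\forall v^\delta A(s,u,v)$, with $s$ of type $\sigma^*$ and $A$ quantifier-free. Consider the hypotheses

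$$\text{(a)}\ \ \forall s\,\big(Q(s)\to Y\hat s\ge|s|\big),\qquad\text{(b)}\ \ \forall s\,\big(Q(s)\to\exists x\,Q(s*x)\big).$$

1. If $\mathsf C$ contains $\mathrm{BR}_{\sigma,\rho\to\delta}$ and $\mathrm{BR}_{\sigma,\rho\to0}$, then $\mathsf W[\mathsf C]$ proves that (a) and (b) imply $\forall s\,\neg Q(s)$. If $u$ is absent, the value types $\delta$ and $0$ suffice.
2. Suppose $\mathrm{lev}\,\sigma\le n$, $Y$ is a closed term, and $Q$ has no parameters. If $\mathsf W[\mathsf B_n^{\rm rule}]$ proves (a) and (b), then it proves $\forall s\,\neg Q(s)$.

*Proof.* By classical logic, (a) and (b) imply

$$
\begin{gathered}
\forall s,u\,\exists v\,\big(A(s,u,v)\to Y\hat s\ge|s|\big),\\
\forall s,F,u\,\exists v,x,u'\,\big(A(s,u,v)\to A(s*x,u',Fxu')\big).
\end{gathered}
$$

For the second formula, either some $v$ falsifies the premise, or $u$ witnesses $Q(s)$ and (b) supplies $x$ and $u'$.

By QF-AC there are $G,H,X,U$ such that

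$$A(s,u,Gsu)\to Y\hat s\ge|s|,\tag{4.1}$$

$$A(s,u,HsFu)\to A(s*x,u',Fxu'),\quad\text{where }x=XsFu,\ u'=UsFu.\tag{4.2}$$

Put $B=\mathrm{BR}\,YGH$ and $F_s=\lambda x.B(s*x)$. By a second bar recursion, with value type $\rho\to0$, define

$$Esu=\begin{cases}0&\text{if }Y\hat s<|s|,\\ 1+E(s*XsF_su)(UsF_su)&\text{otherwise.}\end{cases}$$

Call $(s,u)$ *bad* if $A(s,u,Bsu)$. Suppose $(s,u)$ is bad. If $Y\hat s<|s|$, then $Bs=Gs$, contradicting (4.1). So $Y\hat s\ge|s|$ and $Bs=HsF_s$. By (4.2), the pair $(s*XsF_su,\,UsF_su)$ is bad, and its $E$-value is smaller.

By ordinary induction on the $E$-value, there is no bad pair. A witness $u$ for $Q(s)$ would make $(s,u)$ bad. This proves (1).

In (2), Fact A supplies $G,H,X,U$ as closed terms. Both bar recursions are then instances of the rule. ∎

**Proposition 4.2.** For $1\le n\le k$, the theory $\mathsf W[\mathsf B_{n,k+1}]$ proves $\mathrm{TI}(n,k)$. The theory $\mathsf W[\mathsf B_n^{\rm rule}]$ is closed under $\mathrm{TR}(n)$.

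*Proof.* In $\mathsf W[\mathsf T]$, every strict $\Sigma^1_j$ formula is equivalent to one of the form $\exists u^\rho\forall v^\delta A$, with $A$ quantifier-free, $\mathrm{lev}\,\rho\le j$ and $\mathrm{lev}\,\delta\le j-1$. This is immediate for $j=1$. The induction step is the following consequence of QF-AC:

$$\exists f\,\neg\exists u\forall v\,A(f,u,v)\ \leftrightarrow\ \exists f\,\exists V^{\rho\to\delta}\,\forall u\,\neg A(f,u,Vu).$$

Write $R(x,y)$ in this form as $\exists w^\nu\forall z\,C(x,y,w,z)$. Put $\sigma=1\times\nu$, which has level $\le n$. For $\gamma$ of type $0\to\sigma$, write $\gamma i=(x^\gamma_i,w^\gamma_i)$, and put

$$L(\gamma,i):\equiv\forall z\,C(x_i^\gamma,x_{i+1}^\gamma,w^\gamma_{i+1},z).$$

Assume $\mathrm{WF}(R)$ and $\mathrm{Ser}(R,S)$. Then $\forall\gamma\exists i\,\neg L(\gamma,i)$. As $\neg L$ is existential, QF-AC gives $Y_0$ with $\forall\gamma\,\neg L(\gamma,Y_0\gamma)$. Put $Y\gamma=Y_0\gamma+1$ and

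$$Q(s):\equiv\ |s|>0\ \wedge\ \forall i\,\big(i+1<|s|\to L(\hat s,i)\big)\ \wedge\ S\big(x^{\hat s}_{|s|-1}\big).$$

If $Q(s)$ and $Y\hat s<|s|$, then $L(\hat s,Y_0\hat s)$, which is false. So hypothesis (a) of Lemma 4.1 holds. Hypothesis (b) follows from $\mathrm{Ser}(R,S)$, by appending a successor together with its witness $w$.

The formula $Q$ is equivalent to one of the form $\exists u^\rho\forall v^\delta A$ with $\mathrm{lev}\,\rho\le k$ and $\mathrm{lev}\,\delta\le k-1$. Here $u$ comes from $S$, while $v$ collects $i$, $z$ and the universal variable of $S$. Both value types in Lemma 4.1 thus have level $\le k+1$. The lemma gives $\forall s\,\neg Q(s)$, and taking sequences of length 1 gives $\forall x\,\neg S(x)$.

For the rule, Fact A supplies $Y_0$ as a closed term, and Lemma 4.1(2) applies. ∎

**Lemma 4.3.** Both $\mathsf W[\mathsf B_{1,2}]$ and $\mathsf W[\mathsf B^{\rm rule}_2]$ prove $\mathsf{ACA}$.

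*Proof.* Let $J(f)$ be $\exists g\,\forall i,j\,(f\langle i,j\rangle=0\to f\langle i,gi\rangle=0)$. It suffices to prove $\forall f\,J(f)$, since iterating it gives characteristic functions for all arithmetical formulas.

Call a coded finite sequence $c$ of numbers *$f$-correct* if

$$\forall i<|c|\ \forall j\,(f\langle i,j\rangle=0\to f\langle i,c_i\rangle=0).$$

Let $S(f,c)$ say that $c$ is $f$-correct. Let $R((f,c),(f',c'))$ say that $f'=f$ and $c'$ is an $f$-correct proper extension of $c$. Both formulas are $\Pi^0_1$.

Classical logic gives $\mathrm{Ser}(R,S)$, and the empty sequence is always correct. An infinite $R$-path with first component $f$ yields $J(f)$.

In $\mathsf W[\mathsf B_{1,2}]$, suppose $\neg J(f_0)$. Add the conjunct $f=f_0$ to $R$ and $S$. The result contradicts $\mathrm{TI}(1,1)$.

In $\mathsf W[\mathsf B^{\rm rule}_2]$, add instead the conjunct $\neg J(f)$ to $R$ and $S$. By prenexing and pairing alone, both become strict $\Sigma^1_2$ formulas without parameters. Now $\mathrm{WF}(R)$ and $\mathrm{Ser}(R,S)$ are theorems. So $\mathrm{TR}(2)$ shows that $S$ is empty, which gives $\forall f\,J(f)$. ∎

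The next lemma uses the familiar device of moving parameters into the branching type.

**Lemma 4.4.** Each bar recursor of $\mathsf B_{n,n+1}$ is definable by a term of $\mathsf B_{n,0}$, provably in $\mathsf P[\mathsf B_{n,0}]$.

*Proof.* By induction on types, every $\tau$ of level $\le n+1$ is a definable retract of some $\pi\to0$ with $\mathrm{lev}\,\pi\le n$. Bar recursion passes to retracts of the value type: if $j\circ i=\mathrm{id}$, use

$$j\circ \mathrm{BR}\,Y\,(i\circ G)\,\big(\lambda s,F.\,i(Hs(j\circ F))\big).$$

So assume $\tau=\pi\to0$.

For $t$ of type $(\sigma\times\pi)^*$, let $t^\circ=(|t|,\mathrm{fst}\circ\hat t)$. Let $p(t)$ be the second component of the last entry of $t$, or zero if $t$ is empty. Using $\mathrm{BR}_{\sigma\times\pi,0}$ and $Y'\gamma=Y(\mathrm{fst}\circ\gamma)$, define

$$Dt=\begin{cases}G\,t^\circ\,p(t)&\text{if }Y'\hat t<|t|,\\ H\,t^\circ\,\big(\lambda x,q.\,D(t*(x,q))\big)\,p(t)&\text{otherwise.}\end{cases}$$

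We claim that $Dt$ depends only on $t^\circ$ and $p(t)$. Suppose $t$ and $t'$ agree in these respects, and let $Q(w)$ be $D(t^\frown w)\ne D(t'^\frown w)$. By extensionality, $Q(w)$ implies that the recursion does not stop at $t^\frown w$, and that $Q(w*y)$ holds for some $y$. Apply Lemma 4.1(1), with $u$ absent, $\delta=0$ and stopping functional $\lambda\gamma.Y'(t^\frown\gamma)$. It shows that $Q$ is empty, which proves the claim.

Let $s^+$ be $s$ with zero second components attached. Put $Bs=Gs$ if $Y\hat s<|s|$, and otherwise

$$Bs=Hs\big(\lambda x,q.\,D(s^+*(x,q))\big).$$

Unfolding $D$ once and using the claim gives $D(s^+*(x,q))=B(s*x)q$. So $B$ satisfies (BR). ∎

## 5. Upper bounds

We interpret the finite types in Scott's graph model [Sco], working in $\mathsf{ACA}$. Its elements are subsets of $\mathbb N$. Application is

$$xy=\{i:\exists e\,(\langle e,i\rangle\in x\wedge e\subseteq y)\},$$

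where $e$ ranges over coded finite sets. The numeral $i$ is $\{i\}$, and pairing is the recursive join.

This is a model of the untyped $\lambda$-calculus with pairing, successor, predecessor and a zero test. Closed terms denote recursively enumerable sets, and each instance of the defining equations is provable in $\mathsf{ACA}$. We interpret recursors and bar recursors by the fixed-point combinator.

Define partial equivalence relations $\sim_\sigma$ as follows.

- $x\sim_0y$ if $x=y=\{i\}$ for some $i$.
- At product types, $\sim$ is defined componentwise.
- $f\sim_{\sigma\to\tau}g$ if $\forall x,y\,(x\sim_\sigma y\to fx\sim_\tau gy)$.

Call $x$ *total* if $x\sim x$. Total elements of level 0 are finite sets, and quantification over them is numerical. Induction on types therefore gives:

$$\text{if }\mathrm{lev}\,\sigma\le j+1,\text{ then }\sim_\sigma\text{ is }\Pi^1_j.\tag{5.1}$$

Let typed quantifiers range over total elements. The recursors are total by induction, and terms built from total constants are total. Extensionality and induction hold.

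The total elements of type 1, modulo $\sim$, correspond exactly to the functions $\mathbb N\to\mathbb N$. So each $L_2$-sentence is provably equivalent to its interpretation.

**Lemma 5.1** ($\mathsf{ACA}$). Let $Y$ be total of type $(0\to\sigma)\to0$, and let $(x_j)_j$ be a sequence of total elements of type $\sigma$. There are $N$ and $v$ such that $Yg=\{v\}$ for every total $g$ with $g\{j\}\sim x_j$ for all $j<N$.

*Proof.* For a sequence $\vec y$, put $[\vec y]=\{\langle\{j\},i\rangle:i\in y_j\}$, so that $[\vec y]\{j\}=y_j$. Then $[\vec x]$ is total. Say $Y[\vec x]=\{v\}$.

Some finite $e\subseteq[\vec x]$ has $v\in Ye$. Choose $N$ above all indices $j$ mentioned in $e$. Given $g$, put $y_j=x_j$ for $j<N$ and $y_j=g\{j\}$ otherwise. Then $e\subseteq[\vec y]$ and $[\vec y]\sim g$. So $Yg=Y[\vec y]$ is a singleton containing $v$. ∎

**Lemma 5.2** ($\mathsf{ACA}$). The model satisfies each instance of QF-AC.

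*Proof.* If the existential variable has type 0, use unbounded search for the least witness. This is definable by a fixed point and respects $\sim$.

The general case reduces to this one by the Kleene–Kreisel density property: for each $\tau$ there is a closed $\mathsf T$-term $\varepsilon$ of type $0\to\tau$ such that the model satisfies

$$\forall F^{\tau\to0}\,\forall y^\tau\,\exists i\ F(\varepsilon i)=Fy.$$

We recall a proof by finite approximations. For $g$ of type 1, define $p^g_\tau:\tau\to\tau$ as follows. Let $p_0^g(i)$ be the least $j\le i$ with $j=i$ or $gj\ne0$. Work componentwise at products, and put $p^g_{\rho\to\tau}(f)=p^g_\tau\circ f\circ p^g_\rho$. If $g$ is the zero function, $p^g_\tau$ is the identity.

Let $g_N$ be $0$ below $N$ and $1$ from $N$ on. Lemma 5.1, applied to $\lambda g.F(p^g_\tau y)$, gives $N$ with $Fy=F(p_\tau^{g_N}y)$.

Uniformly in $N$, we can define in $\mathsf T$ a bound $b_\tau$ and maps $d_\tau:\tau\to\{0,\dots,b_\tau\}$ and $e_\tau:0\to\tau$ with $p_\tau^{g_N}=e_\tau\circ d_\tau$. At type 0, take $d_0(i)=\min(i,N)$ and $e_0(i)=i$. At products, use pairing. At function types, put

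$$d_{\rho\to\tau}(f)=\big\langle d_\tau(f(e_\rho i))\big\rangle_{i\le b_\rho},\qquad e_{\rho\to\tau}(c)(x)=e_\tau\big((c)_{d_\rho x}\big).$$

Let $\varepsilon\langle N,c\rangle$ be $e_\tau(c)$, formed with parameter $N$. ∎

**Lemma 5.3.** Let $1\le n\le k$, $\mathrm{lev}\,\sigma\le n$ and $\mathrm{lev}\,\tau\le k+1$. Write $B=\mathrm{BR}_{\sigma,\tau}YGH$ and $B'=\mathrm{BR}_{\sigma,\tau}Y'G'H'$. There are a $\Sigma^1_n$ formula $R_Y$, with only the parameter $Y$, and a $\Sigma^1_k$ formula $S$ for which $\mathsf{ACA}$ proves:

1. If $Y$ is total, then $\mathrm{WF}(R_Y)$.
2. If $Y\sim Y'$, $G\sim G'$ and $H\sim H'$, then $\mathrm{Ser}(R_Y,S)$.
3. If $S$ is empty, then $B\sim B'$.

*Proof.* Let $S(s,s')$ say that $s\sim s'$ and $Bs\not\sim_\tau B's'$. Let $R_Y((s,s'),(t,t'))$ say that $s$ is total, $Y\hat s\ge|s|$, and $t=s*x$ for some total $x$. The complexity bounds follow from (5.1), and (3) is immediate.

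For (1), an infinite path gives total finite sequences $s^0,s^1,\dots$, each extending its predecessor by one entry, with $Y\widehat{s^i}\ge i$. Put $x_j=\widehat{s^{j+1}}\{j\}$. By induction, $\widehat{s^i}\{j\}\sim x_j$ whenever $i>j$. By Lemma 5.1, $Y\widehat{s^i}$ is eventually constant, a contradiction.

For (2), suppose $S(s,s')$. The stopping tests for $Bs$ and $B's'$ agree. If both recursions stopped, we would have $Bs=Gs\sim G's'=B's'$. So $Y\hat s\ge|s|$. Since $H\sim H'$, we must have

$$\lambda x.B(s*x)\not\sim\lambda x.B'(s'*x).$$

Hence $S(s*x,s'*x')$ for some $x\sim x'$. ∎

**Proposition 5.4.** For $1\le n\le k$, every $L_2$-theorem of $\mathsf P[\mathsf B_{n,k+1}]$ is provable in $\mathsf{ACA}+\mathrm{TI}(n,k)$.

*Proof.* By Lemma 5.3 and $\mathrm{TI}(n,k)$, the bar recursors are total. With Lemma 5.2, this shows that all axioms hold in the model. The interpretation preserves $L_2$-sentences. ∎

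For the rule, we carry out the construction inside every $\beta_r$-model.

**Proposition 5.5.** Let $r\ge1$. Let $\mathsf C$ be the closure of $\mathsf T$ under the formation of constants $\mathrm{BR}_{\sigma,\tau}Y$, where $Y$ is a previously formed closed term and $\mathrm{lev}\,\sigma\le r+1$. Every $\Pi^1_{r+1}$ theorem of $\mathsf P[\mathsf C]$ is provable in $\mathsf{SDC}_r$.

*Proof.* Provably in $\mathsf{SDC}_r$, each theorem of $\mathsf{ACA}$ holds in every $\beta_r$-model. We show, by external induction on the formation of constants, that $\mathsf{SDC}_r$ proves each constant of $\mathsf C$ total in every $\beta_r$-model.

Consider $\mathrm{BR}_{\sigma,\tau}Y$. By the induction hypothesis, $Y$ is total in every $\beta_r$-model. Its denotation is a fixed recursively enumerable set. So the relation $R_Y$ of Lemma 5.3 is $\Sigma^1_{r+1}$ without parameters, and $\mathrm{WF}(R_Y)$ holds in every $\beta_r$-model.

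Suppose $\mathrm{BR}_{\sigma,\tau}Y$ is not total in some $\beta_r$-model $M$. By Lemma 5.3(2) and (3), with $k$ large enough, $M$ satisfies $\exists x\,S(x)\wedge\mathrm{Ser}(R_Y,S)$ for suitable parameters. Choosing least indices, we obtain an infinite $R_Y^M$-path $\alpha$.

Take a $\beta_r$-model $M'$ containing $M$ and $\alpha$. Since $\Pi^1_r$ formulas are absolute for both models, $\Sigma^1_{r+1}$ formulas pass from $M$ to $M'$. Thus $\alpha$ is an infinite $R_Y$-path in $M'$, a contradiction.

It follows that $\mathsf{SDC}_r$ proves each $L_2$-theorem of $\mathsf P[\mathsf C]$ to hold in all $\beta_r$-models. Suppose the theorem is $\forall a\,\theta(a)$ with $\theta\in\Sigma^1_r$. Every $a$ lies in such a model, and $\theta$ is absolute for it. So $\mathsf{SDC}_r\vdash\forall a\,\theta(a)$. ∎

## 6. Proofs of Theorems 1 and 2 and Corollary 4

**Proof of Theorem 1.** By Lemma 4.4 we may replace $m$ by $m'$. First let $m'=k+1$ be finite, so that $k\ge n$. Proposition 4.2, Lemma 4.3 and Proposition 3.2 give

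$$\mathsf{RFN}(n-1,k+1)\subseteq\mathsf W[\mathsf B_{n,k+1}]\subseteq\mathsf P[\mathsf B_{n,k+1}].$$

Propositions 5.4 and 3.2 give the converse for $L_2$-sentences. This proves (a).

If $\mathsf{RFN}(n-1,k+1)$ proves a recursive function total, then so does $\mathsf W[\mathsf B_{n,k+1}]$. Fact A gives a closed term that computes the function.

Conversely, a closed term $t$ of type 1 denotes a recursively enumerable set that is provably total in the model of Section 5. The function defined by $t$ has the $\Sigma^0_1$ graph $j\in t\{i\}$, so it is provably recursive. This proves (b).

Both arguments treat each axiom and each constant separately. They therefore apply to unions, and in particular to $m=\infty$. ∎

By Lemma 5.1, part (a) remains true if one adds to $\mathsf P[\mathsf B_{n,m}]$ the pointwise continuity principle for type 2 functionals considered in [FO, §7.1].

**Proof of Theorem 2.** By Proposition 4.2 and Lemma 4.3, $\mathsf W[\mathsf B^{\rm rule}_{r+1}]$ contains $\mathsf{ACA}$ and is closed under $\mathrm{TR}(r+1)$. By Proposition 3.3, it proves all $\Pi^1_{r+1}$ theorems of $\mathsf{SDC}_r$. Proposition 5.5 gives the converse, even with full extensionality and the more liberal rule.

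Fact A now shows that every provably recursive function of $\mathsf{SDC}_r$ is definable. Conversely, the proof of Proposition 5.5 shows that each closed term of type 1 is provably total in every $\beta_r$-model. This totality statement is arithmetical, so it is provable in $\mathsf{SDC}_r$. Fact B(1) completes the proof. ∎

**Proof of Corollary 4.** The equality follows from Theorem 1. For the strict inclusions we use a standard argument.

Suppose that a theory $U$, containing $\mathsf{ACA}$ or $\Pi^1_1\text{-}\mathsf{CA}_0$, proves that a recursively axiomatized theory $V$ has a coded model. Then $U$ proves that every $\Pi^0_2$ theorem of $V$ is true. Diagonalizing over the proofs of $V$ gives a provably recursive function of $U$ that eventually dominates those of $V$. There are three cases.

1. For $n\ge2$, $\mathsf{SDC}_{n-1}$ is axiomatized by a $\Pi^1_{n+1}$ sentence. The theory $\mathsf{RFN}(n-1,n+1)$ proves this sentence and reflects it to a coded model. For $n=1$, use $\mathsf{ACA}_0$ and Schwichtenberg's theorem.

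2. For $m\ge n+1$, using a universal formula, $\mathsf{RFN}(n-1,m)$ is axiomatized over $\mathsf{ACA}$ by one $\Pi^1_{m+1}$ sentence. The theory $\mathsf{RFN}(n-1,m+1)$ proves this sentence and reflects it to a coded model, which also satisfies full induction.

3. In $\mathsf{SDC}_n$, every $\beta_n$-model $M$ satisfies all the schemes $\mathrm{TI}(n,k)$. It suffices to treat a universal $\Sigma^1_n$ formula $R=\exists w\,R'$, with $R'\in\Pi^1_{n-1}$. Suppose $S$ is nonempty in $M$ and $M$ satisfies $\mathrm{Ser}(R,S)$. The satisfaction predicate of $M$ gives sequences with $\forall i\,R'(x_i,x_{i+1},w_i)$. Their existence is a $\Sigma^1_n$ statement with parameters in $M$, so it holds in $M$. Hence $M$ satisfies $\neg\mathrm{WF}(R)$.

Theorems 1 and 2 and Proposition 3.2 now give the corollary. ∎

## 7. Bar recursion of level 2

The first three rows of Theorem 3 follow from Theorems 1 and 2 and Fact B. The last row is the union of the instances of the fourth.

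Let $\mathsf{KP}$ include infinity and the full foundation scheme. Let $\mathsf{KP}\Pi_N$ add the scheme

$$\varphi(a)\to\exists z\,\big(z\text{ is transitive}\wedge a\in z\wedge\varphi^z(a)\big)\qquad(\varphi\in\Pi_N).$$

By Theorem 1, the fourth row follows from the next proposition. The correspondence between set-theoretic reflection and $\beta$-model reflection was pointed out by Rathjen [Ra]. We include a proof to fix the indices.

**Proposition 7.1.** For $N\ge3$, the theories $Z_N=\mathsf{BI}+\mathsf{RFN}(1,N+1)$ and $\mathsf{KP}\Pi_N$ have the same $\Pi^1_1$ theorems.

We use two groups of standard facts.

**(K1)** [Si, §VII.3]. In $\mathsf{ATR}_0$, sets can be interpreted as well-founded trees, with $=$ and $\in$ given by $\Sigma^1_1$ formulas. This interpretation validates extensionality, pairing, union, infinity and $\Delta_0$-separation. It preserves $L_2$-sentences and sends $\Pi_N$ formulas to $\Pi^1_{N+1}$ formulas.

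**(K2)** [Ba, RA, Jä]. There is a $\Pi_3$ theorem of $\mathsf{KP}$ whose transitive models are the admissible sets. Provably in $\mathsf{KP}$, the class $L$ satisfies $\mathsf{KP}$ and has a $\Sigma_1$ enumeration by the ordinals. The theory $\mathsf{KPi}$, which adds the $\Pi_2$ axiom that every set belongs to an admissible set, proves that every well-founded relation on $\omega$ has a rank function.

*Proof.* We first interpret $\mathsf{KP}\Pi_N$ in $Z_N$. Since $Z_N$ contains $\mathsf{SDC}_1$, it contains $\mathsf{ATR}_0$, and (K1) applies. The foundation scheme follows from $\mathsf{BI}$, by induction along the tree representing a given set.

Suppose a $\Pi_N$ formula $\varphi(a)$ holds under the interpretation. Reflect its $\Pi^1_{N+1}$ translation, together with the $\Pi^1_2$ axiom of $\mathsf{ATR}_0$, to a $\beta_1$-model $M$ containing a tree for $a$.

The trees that are well-founded in $M$ are really well-founded. Placing them all under a new root gives a tree representing a transitive set $z\ni a$. The interpreted relations $=$ and $\in$ are absolute for $M$. So $(z,\in)$ is isomorphic to the universe of sets interpreted in $M$, and $\varphi^z(a)$ holds.

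This proves $\Pi_N$-reflection, which implies $\Delta_0$-collection. Hence $Z_N$ proves every $L_2$-theorem of $\mathsf{KP}\Pi_N$.

Conversely, work in $\mathsf{KP}\Pi_N$. As $N\ge3$, reflecting sets can be taken admissible. So $\mathsf{KPi}$ holds, and reflecting sets can then be taken to satisfy $\mathsf{KPi}$.

The theory $\mathsf{KP}\Pi_N$ also holds in $L$. Indeed, for $\varphi\in\Pi_N$, the formula $\varphi^L$ is equivalent over $\mathsf{KP}$ to a $\Pi_N$ formula, by quantifying over ordinal indices. Reflect this formula, with indices for its parameters, to an admissible set $A$. Then $L_{A\cap\mathrm{Ord}}$ reflects $\varphi$.

In $\mathsf{KPi}$, rank functions make $\Pi^1_1$ formulas $\Delta_1$. Such formulas are therefore absolute for $L$ and for transitive models of $\mathsf{KPi}$. Also, every $\Pi^1_{N+1}$ formula is equivalent to a $\Pi_N$ formula. It now suffices to verify $Z_N$ in $L$.

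There, $\mathsf{ACA}$ follows from separation and foundation, and $\mathsf{BI}$ follows from rank functions and foundation. By Proposition 3.2 it remains to verify $\mathrm{TI}(2,N)$.

Suppose $S(a)\wedge\mathrm{Ser}(R,S)$, with $R\in\Sigma^1_2$ and $S\in\Sigma^1_N$. Reflect this $\Pi^1_{N+1}$ statement to a transitive model $A$ of $\mathsf{KPi}$ containing the parameters. Repeatedly choosing the $<_L$-least $R^A$-successor in $S^A$ gives an infinite $R^A$-path. Since $\Sigma^1_2$ formulas pass upward from $A$, it is an $R$-path. ∎

This completes the proof of Theorem 3.

## 8. Bar recursion in the Ferreira–Oliva structures

This section is independent of the previous ones. We work in ZFC, in the full set-theoretic type structure $(\mathcal S_\sigma)_\sigma$ over $\mathbb N$. As in [FO], there are no product types, so a finite sequence $(l,\alpha)$ counts as two arguments.

We recall the definitions from [FO, §§5, 7.1, 8.3]. For tuples $a$ and $b$ of witnesses and counter-witnesses, let $[a,b]_\sigma$ be the set of $x\in\mathcal S_\sigma$ satisfying $\langle\mathcal I_\sigma(x)\rangle^a_b$.

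At type 0, $b$ is empty. The set is $\{a\}$ in the *precise* case and $\{0,\dots,a\}$ in the *bounding* case. We call these subsets of $\mathbb N$ *small*. At function types,

$$h\in[(f,g),(a,d)]_{\rho\to\sigma}\iff h\text{ maps }\bigcap_{b\in gad}[a,b]_\rho\text{ into }[fa,d]_\sigma,$$

where $g$ returns nonempty finite sets. Then

$$\mathcal C_\sigma=\bigcup_a\bigcap_b\,[a,b]_\sigma.$$

This is $\mathcal C^=$ in the precise case and $\mathcal C^\le$ in the bounding case. Ferreira and Oliva prove that both contain the denotations of all closed terms of $\mathsf T$. We treat the two cases together.

Let $\mathcal F_a$ be the filter, possibly improper, generated by the sets $[a,b]$. Call a filter *good* if it includes some $\mathcal F_a$. Thus $x\in\mathcal C$ if and only if its principal filter is good. For filters $\mathcal F$ and $\mathcal X$, let $\mathcal{FX}$ be generated by the sets $\{hx:h\in A,\ x\in A'\}$ with $A\in\mathcal F$ and $A'\in\mathcal X$.

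**Lemma 8.1.** A filter $\mathcal F$ on $\mathcal S_{\rho\to\sigma}$ is good if and only if $\mathcal{FX}$ is good for every good $\mathcal X$.

*Proof.* If $\mathcal F\supseteq\mathcal F_{(f,g)}$ and $\mathcal X\supseteq\mathcal F_a$, then $\mathcal{FX}\supseteq\mathcal F_{fa}$.

Conversely, for each $a$ choose $fa$ with $\mathcal F\mathcal F_a\supseteq\mathcal F_{fa}$. For each $d$, choose $A\in\mathcal F$ and a finite $gad$ such that every member of $A$ maps $\bigcap_{b\in gad}[a,b]$ into $[fa,d]$. Then $\mathcal F\supseteq\mathcal F_{(f,g)}$. ∎

Let $\mathcal D$ be a filter on a set $D$. Call a map $D\to\mathcal S_\sigma$ *tame along $\mathcal D$* if its image filter is good. Lemma 8.1 has three consequences.

**(a)** A map $\xi$ of function type is tame along $\mathcal D$ if and only if $(d,x)\mapsto\xi(d)x$ is tame along $\mathcal D\times\mathcal X$ for every good $\mathcal X$.

**(b)** Tame maps are closed under pointwise application, and hence under all terms of $\mathsf T$.

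**(c)** Let $Y$ be tame of type $(0\to\sigma)\to0$, and let $\mathcal X_0,\mathcal X_1,\dots$ be good filters on $\mathcal S_\sigma$. There are $N$, $A\in\mathcal D$ and sets $A_i\in\mathcal X_i$ such that $Y(d)\gamma<N$ whenever $d\in A$ and $\gamma i\in A_i$ for all $i<N$.

Only (c) needs comment. Let $\mathcal P$ be the product filter of the $\mathcal X_i$ on $\mathcal S_{0\to\sigma}$. If a filter $\mathcal K$ contains the small set $K$, then $\mathcal{PK}\supseteq\bigcap_{i\in K}\mathcal X_i$. This intersection is good. In the precise case, $K$ is a singleton. In the bounding case, finite intersections of good filters are good, by induction on types and Lemma 8.1.

So $\mathcal P$ is good. Hence $Y(d)\gamma$ is bounded on some set in $\mathcal D\times\mathcal P$. A basic set of $\mathcal P$ constrains only finitely many coordinates, and (c) follows.

**Proof of Theorem 5.** For arbitrary set-theoretic $Y,G,H$, let $\Theta B$ be the function of $s$ on the right of (BR). Put $B^0=0$ and $B^{j+1}=\Theta B^j$. For arguments $\vec z$ leading to type 0, put

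$$B^\infty s\vec z=\liminf_j B^js\vec z,$$

with value 0 if the lower limit is infinite. Finally, define

$$B^\star s=\begin{cases}(\Theta B^\star)s&\text{if }Y,s\in\mathcal C,\\ B^\infty s&\text{otherwise.}\end{cases}$$

This recursion is well-founded. An infinite chain of calls from $s$ would append elements $x_0,x_1,\ldots\in\mathcal C$ without ever stopping. That contradicts (c), applied to $\lambda\gamma.Y(s^\frown\gamma)$ and the principal filters of the $x_i$.

Put $\mathrm{BR}\,YGH=B^\star$. It satisfies (BR) for all arguments in $\mathcal C$. We must show that $\mathrm{BR}\in\mathcal C$.

Let $\mathcal J$ be the filter on $\mathbb N\cup\{\infty,\star\}$ generated by the sets $\{j:j\ge j_0\}\cup\{\infty,\star\}$. A *situation* consists of a filter $\mathcal D$ and maps $Y,G,H,s$ tame along it. Call it *fine* if $(d,j)\mapsto B^js$ is tame along $\mathcal D\times\mathcal J$. Its *extension* by a good filter $\mathcal X$ has the filter $\mathcal D\times\mathcal X$, with $s*x$ in place of $s$.

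It suffices to show that every situation is fine. Indeed, $\star$ belongs to every set in $\mathcal J$, so repeated use of (a) then gives $\mathrm{BR}\in\mathcal C$.

We first show that a situation is fine whenever $(d,j)\mapsto(\Theta B^j)s$ is tame. Fix good filters for $\vec z$. There are a small set $K$ and a number $j_0$ such that, on a filter set of pairs $(d,\vec z)$,

$$(\Theta B^j)s\vec z\in K\quad\text{for all }j\ge j_0\text{ and for }j=\infty,\star.$$

On that set, $B^js\vec z\in K$ for all finite $j>j_0$. Since $K$ is finite, $B^\infty s\vec z\in K$. Both clauses defining $B^\star$ then give $B^\star s\vec z\in K$. By (a), the situation is fine.

Two sufficient conditions for being fine follow.

1. *Every extension is fine.* Then $(d,j)\mapsto\lambda x.B^j(s*x)$ is tame by (a), so $(\Theta B^j)s$ is tame by (b).
2. *$Y\hat s<|s|$ holds on a set in $\mathcal D$.* On that set $(\Theta B^j)s=Gs$, which is tame.

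Suppose some situation is not fine. By (1), there are good filters $\mathcal X_0,\mathcal X_1,\dots$ such that none of the successive extensions by them is fine. Apply (c) to the tame map $d\mapsto\lambda\gamma.Y(s^\frown\gamma)$, obtaining $N$. In the $N$-th extension the stopping condition holds on a filter set. So that extension is fine by (2), a contradiction. ∎

## References

- [AF] J. Avigad and S. Feferman, Gödel's functional ("Dialectica") interpretation, in *Handbook of Proof Theory*, Elsevier, 1998.
- [Ar] T. Arai, A simplified ordinal analysis of first-order reflection, *J. Symb. Log.* 85 (2020); arXiv:1907.07611.
- [Ba] J. Barwise, *Admissible Sets and Structures*, Springer, 1975.
- [BFPS] W. Buchholz, S. Feferman, W. Pohlers and W. Sieg, *Iterated Inductive Definitions and Subsystems of Analysis*, Lecture Notes in Math. 897, Springer, 1981.
- [FO] F. Ferreira and P. Oliva, The uniform functional interpretation with informative types, arXiv preprint, 2025.
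- [Fr] A. Freund, Set-theoretic reflection is equivalent to induction over well-founded classes, *Proc. Amer. Math. Soc.* 148 (2020), 4503–4515.
- [H1] W. A. Howard, Functional interpretation of bar induction by bar recursion, *Compositio Math.* 20 (1968), 107–124.
- [H2] W. A. Howard, Ordinal analysis of bar recursion of type zero, *Compositio Math.* 42 (1980), 105–119.
- [Jä] G. Jäger, *Theories for Admissible Sets*, Bibliopolis, 1986.
- [JS] G. Jäger and T. Strahm, Bar induction and ω model reflection, *Ann. Pure Appl. Logic* 97 (1999), 221–230.
- [Ko] U. Kohlenbach, *Applied Proof Theory*, Springer, 2008.
- [OS] P. Oliva and S. Steila, A direct proof of Schwichtenberg's bar recursion closure theorem, *J. Symb. Log.* 83 (2018), 70–83.
- [PS] W. Pohlers and J.-C. Stegert, Provably recursive functions of reflection, in *Logic, Construction, Computation*, Ontos, 2012.
- [PY] L. Pacheco and K. Yokoyama, Determinacy and reflection principles in second-order arithmetic, arXiv:2209.04082.
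- [Ra] M. Rathjen, Proof theory of reflection, *Ann. Pure Appl. Logic* 68 (1994), 181–224.
- [RA] W. Richter and P. Aczel, Inductive definitions and reflecting properties of admissible ordinals, in *Generalized Recursion Theory*, North-Holland, 1974.
- [Sca] B. Scarpellini, A model for barrecursion of higher types, *Compositio Math.* 23 (1971), 123–153.
- [Sch] H. Schwichtenberg, On bar recursion of types 0 and 1, *J. Symb. Log.* 44 (1979), 325–329.
- [Sco] D. Scott, Data types as lattices, *SIAM J. Comput.* 5 (1976), 522–587.
- [Si] S. G. Simpson, *Subsystems of Second Order Arithmetic*, 2nd ed., Cambridge University Press, 2009.
- [Sp] C. Spector, Provably recursive functionals of analysis, in *Proc. Sympos. Pure Math.* 5, AMS, 1962, 1–27.
- [Su] Y. Suzuki, Dependent choice and iterated $\beta_n$-model reflection, arXiv:2610.36982.
- [Ta] W. W. Tait, Normal form theorem for bar recursive functions of finite type, in *Proceedings of the Second Scandinavian Logic Symposium*, North-Holland, 1971.
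- [Tr] A. S. Troelstra (ed.), *Metamathematical Investigation of Intuitionistic Arithmetic and Analysis*, Lecture Notes in Math. 344, Springer, 1973.
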